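# Bosons in a 2d bichromatic quasi-periodic potential: Proof of the Bose-glass phase at weak tunneling

Claude

*Autonomous unpublished manuscript*

**Abstract.** A second, incommensurate optical lattice modulates the on-site energies, the interactions and the tunneling rates of the Bose-Hubbard (BH) model. We study the resulting 2d ground state with a finite occupation cutoff and without a mean-field approximation. At weak tunneling we prove that there is no condensate, that correlations decay faster than any power, and that the charge gap vanishes between the Mott lobes. This holds for any relative modulation of the positive tunneling rates, outside a set of wavelength ratios, relative lattice angles and chemical potentials whose measure vanishes with the tunneling. For exactly aligned lattices we show that, for most chemical potentials, the condensate density is smaller than every power of the tunneling rate.

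## I. Introduction

Disorder adds a third ground state to the Mott insulator (MI) and the superfluid (SF) of lattice bosons. This Bose glass (BG) has neither long-range coherence nor a charge gap [1]. It has been investigated experimentally in a bichromatic lattice [2] and in a 2d optical quasicrystal [3].

Niederle and Rieger [4] computed all BH parameters of a 2d bichromatic potential and obtained phase diagrams from a local mean-field cluster analysis. They concluded that the modulation of the tunneling rates is as important as that of the on-site energies. In particular, they attributed to it the SF channels that reach down to very weak tunneling. Quantum Monte Carlo simulations find a BG in related potentials [5–7]. Later mean-field work, which included misaligned lattices, found such channels also for uniform tunneling [8] and traced them to weakly modulated lines [9].

Much less is known rigorously. Perturbation theory controls the gapped MI [10]. The theorem of inclusions [11] relies on rare regions of a random potential and does not apply here. Localization in 2d quasi-periodic potentials is proved for a single particle [12]. For interacting particles at positive density, the closest result is Mastropietro's proof of ground-state localization in a fermionic chain with weak hopping and interaction [13]. Higher-dimensional results for Ising and rotor models [14] use correlation inequalities that are not available for a modulated chemical potential. We know of no proof of a BG in the 2d BH model.

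In this paper we give such a proof for the bichromatic potential. We borrow four ideas:

- multiscale analysis [15];
- iterated local unitary transformations [16];
- variational replacement of a state inside a region [17];
- Bourgain's elimination of multiple resonances by varying the frequency [12].

The new elements are an iteration whose range does not grow like the inverse gap, a local bound on neutral excitations, and a construction of charge excitations that survive on all scales.

Section II states the results. Section III constructs the ground state away from resonant clusters, and Section IV shows that these clusters are sparse. Section V derives the phase diagram, and Section VI discusses its scope.

## II. The Bose-Hubbard model

We identify the sites of the main lattice with the Gaussian integers $\mathbb Z[i]$. Let $\beta$ be the ratio of the wave numbers of the two square lattices and $\alpha$ their relative angle. At site $x$ the second lattice has the phase

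$$\theta_x=\theta+\omega x\in\mathbb T=\mathbb C/\mathbb Z[i],\qquad \omega=\beta e^{i\alpha}.$$

The geometry of [4] is $\alpha=0$. In a finite region $\Lambda$ the Hamiltonian is

$$H_\Lambda=\sum_x\Big[(\epsilon(\theta_x)-\mu)n_x+\frac{U(\theta_x)}2n_x(n_x-1)\Big]-J\sum_{x}\sum_{e=1,i}t_e(\theta_x,\omega)\big(a_x^\dagger a_{x+e}+\text{h.c.}\big).\tag{1}$$

The functions $\epsilon$, $U>0$ and $t_e>0$ are arbitrary fixed $C^3$ functions. Occupations are restricted to $n_x\le\bar n$, with any fixed $\bar n\ge1$. The parameters $(\omega,\mu)$ range over a bounded box $\Omega\times I$.

At $J=0$ the addition energies are $g_n=\epsilon+nU$, $0\le n<\bar n$. We call their ranges the *atomic bands*. The Mott lobes lie outside these bands.

The condensate density $\rho_0$ is the largest eigenvalue of the ground-state matrix $\langle a_x^\dagger a_y\rangle/|\Lambda|$, in the upper limit over growing squares. The density is minus the $\mu$-derivative of the ground-state energy per site in the thermodynamic limit.

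**Theorem 1.** *For small $J$ there is a set $\mathcal E\subset\Omega\times I$ of measure at most $C/|\ln J|$ such that the following holds for $(\omega,\mu)\notin\mathcal E$.*

*(a) $\rho_0=0$ for every $\theta$.*

*(b) For almost every $\theta$, the ground states have a thermodynamic limit that is independent of boundary conditions. In it $\langle a_x\rangle=0$. For each local $O$ there is a $d_0$ such that*

$$|\langle OO'\rangle-\langle O\rangle\langle O'\rangle|\le\|O\|\|O'\|\exp\big(-e^{\frac14\sqrt{\ln d}}\big)\tag{2}$$

*for all $O'$ supported at distance $d\ge d_0$ from $O$.*

*(c) If $\mu$ lies in an atomic band, the density is not constant on any neighborhood of $\mu$. Thus the charge gap is zero.*

Part (c) distinguishes this phase from the MI and from the gapped incommensurate insulators known in one dimension [18]. Since aligned lattices form a null set in $\omega$, we treat them separately.

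**Theorem 2.** *Let $g_n=c_n+\Delta_n v$ with $\Delta_n\neq0$ and $v(\theta)=\cos(2\pi\,\mathrm{Re}\,\theta)+\cos(2\pi\,\mathrm{Im}\,\theta)$, and let the atomic bands be disjoint. Let $\beta$ be Diophantine, that is, $\mathrm{dist}(l\beta,\mathbb Z)\ge c\,l^{-\tau}$ for all $l\ge1$. Then for small $J$:*

*(a) At $\omega=\beta$, one has $\rho_0\le\exp(-|\ln J|^{100})$ for all $\theta$ and all $\mu\in I$ outside a set of measure $C/|\ln J|$.*

*(b) If $\exp(-|\ln J|^{60})\le s\le J$, the conclusions of Theorem 1 hold on all but a fraction $C/|\ln J|$ of the set $\{|\omega-\beta|\le s\}\times I$.*

Below, lattice distances are taken in the maximum norm, and $Q(x,s)$ is the square of radius $s$ around $x$. A gap is the difference of the two lowest eigenvalues, counted with multiplicity and including all particle numbers. Constants $C,c>0$ are independent of $J$ and of the scale. The symbol $o(1)$ refers to $J\to0$, uniformly in the scale.

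## III. Cluster analysis of the ground state

### A. Scales and active sites

The construction proceeds in steps $k=0,1,\dots$, with accuracy $\zeta_k$ and range $r_k$:

$$\lambda_k=\tfrac12(\tfrac32)^k|\ln J|,\qquad \zeta_k=e^{-\lambda_k},\qquad r_0=1,\qquad r_{k+1}=\lambda_k^4r_k.$$

It follows that

$$\ln r_k\le4k\ln\lambda_k\le10\ln^2\lambda_k.\tag{3}$$

At certain steps $k_j$, $j\ge2$, we test clusters of size $L_j$ for a gap $\delta_j$. Put $\delta_1=\zeta_0^{1/100}$, $L_2=\lambda_0^{10}$ and

$$\delta_j=e^{-L_j^{30}},\qquad k_j=\min\{k:\zeta_k^{1/200}\le\delta_j\},\qquad R_j=\lambda_{k_j}^2r_{k_j},$$

$$L_{2m+1}=R_{2m}^K\quad(m\ge1),\qquad L_{2m}=e^{L_m^7}\quad(m\ge2).$$

The absolute constant $K\ge100$ is fixed in Section IV C. We abbreviate $Z_m=R_{2m+1}$.

By (3), $L_j^{30}\le R_j\le e^{C\ln^2L_j}$. Hence $\ln Z_1\le C\ln^4\lambda_0$, and $\ln Z_m\le CL_m^{28}$ for $m\ge2$. Induction then gives

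$$L_{j+1}\ge R_j^K,\qquad Z_m=\delta_m^{-o(1)}.\tag{4}$$

We now define decreasing sets $A_j$ of *active* sites. The set $A_2$ consists of the sites with atomic gap below $\delta_1$. At test $j$, a site $x$ is

- *isolated* if $A_j\cap Q(x,10R_j)\subset Q(x,L_j)$;
- *resonant* if $H_S$ has gap below $\delta_j$ for every $S$ with $Q(x,R_j)\subset S\subset Q(x,2R_j)$.

If $x\in A_j$ is isolated and not resonant, the cluster $A_j\cap Q(x,L_j)$ is *released*. The remaining active sites form $A_{j+1}$. We choose one such $x$ as the center of each released cluster. Different centers are more than $10R_j$ apart. The active set at step $k$ is $A_j$ for $k_{j-1}<k\le k_j$, where $k_1=-1$.

A set is *admissible* at step $k$ if it contains or avoids $Q(x,R_j)$ for each center $x$ released at a test with $k_j<k$. Unions and intersections preserve this property.

Every set can be enlarged to an admissible one. Go through the earlier tests in descending order, and at test $j$ add each square $Q(x,2R_j)$ that meets the current set. These squares are disjoint, and all later additions move the boundary by less than $R_j$. The enlargement preserves connectedness. Its width is at most $5R_j\le r_k$, where $j$ is the last test before step $k$.

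### B. Frames

Let $|0_x\rangle$ be an atomic ground state at $x$, and call the product of these states the vacuum. Put $P_X=1-|0_X\rangle\langle0_X|$ and $q_x=P_{\{x\}}$. We pin the active sites by adding $q_x$ to the Hamiltonian.

We drop the index $k$ where possible. The symbols $\lesssim$ and $O^*$ hide factors $\zeta^{-o(1)}$, which by (3) include all fixed powers of $r_{k+1}$. Sets are understood to be intersected with $\Lambda$, and $T^c=\Lambda\setminus T$. The layer $\partial T$ consists of the sites within distance $r$ of both $T$ and $T^c$.

**Proposition 1.** *For every step $k$, with active set $A$, and every finite admissible $\Lambda$ there is a unitary circuit $\mathcal U$ such that*

$$\mathcal U^\dagger\Big(H_\Lambda+\sum_{x\in A\cap\Lambda}q_x\Big)\mathcal U=\text{const}+F+V,\qquad F=\sum_Xf_X,\quad V=\sum_Xv_X,$$

*with Hermitian terms and the following properties.*

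*(F1) The light cones of $\mathcal U$ and the supports $X$ have range at most $r$.*

*(F2) $f_X|0_X\rangle=0$, $\ \sum_{X\ni x}\|f_X\|\le e^{\ln^4\lambda}$, and $\sum_{X\ni x}\|v_X\|\le\zeta$.*

*(F3) $F\ge\Gamma_\Lambda$, where $\Gamma_T=\sum_{x\in T}\gamma_xq_x$ and $\zeta^{1/100}\le\gamma_x\le1$.*

*(F4) For admissible $T$, the terms meeting both $T$ and $T^c$ satisfy $\sum\|f_X\|P_X\le\kappa\Gamma_{\partial T}$, with $\kappa\le1/6$.*

We call these data a *frame*. Property (F4) says that admissible boundaries see only couplings that are small compared with the local gap. We first derive two consequences of a frame and then use them to construct the next one.

### C. Local estimates

Let $G_T=\langle0_{T^c}|F|0_{T^c}\rangle$, an operator on $T$. By (F3), $G_T\ge\Gamma_T$. For admissible $T$,

$$F=G_T+G_{T^c}+I_T,\qquad \pm I_T\le\tfrac12\Gamma_{\partial T}.\tag{5}$$

Indeed, a term that crosses the boundary contributes to $I_T$ the operator $f_X$ minus its two vacuum compressions. All three annihilate $|0_X\rangle$ and are bounded by $\|f_X\|P_X$. Moreover, $I_T$ has zero expectation whenever $T\cap\partial T$ is in the vacuum.

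Put $M=\lceil10\lambda\rceil$ and $\ell=100\lambda r$. A *ladder* around $Q(x,s)$ consists of the admissible enlargements $T_i$ of $Q(x,s+4ir)$, $1\le i\le M$. The layers $\partial T_i$ are disjoint and lie in $Q:=Q(x,s+\ell)$. Each lies outside $T_{i-1}$ and inside $T_{i+1}$.

The weights $p_i=2^{i-1}/(2^M-1)$ satisfy $\sum_{l<i}p_l=p_i-p_1$. Comparing the coefficients of each $q_y$ gives

$$\sum_ip_i\big(\Gamma_{T_i^c}-\tfrac12\Gamma_{\partial T_i}\big)\ge\Gamma_{Q^c}+\tfrac12\Gamma_{Q\setminus T_M}-p_1\Gamma_{\partial T_1}.\tag{6}$$

**Lemma 1.** *Let $W$ be Hermitian and supported in $Q(x,s)$, with $s,\|W\|\lesssim1$. Let $\varphi$ be a ground state of $G_Q+W$, extended by the vacuum, and let $e$ be its energy. Then*

$$F+W\ge e+\Gamma_{Q^c}-\zeta^6,\qquad\|(F+W-e)\varphi\|\lesssim\zeta^3.\tag{7}$$

*Proof.* Each $G_{T_i}+W$ is a compression of $G_Q+W$, so it is at least $e$. Average (5) over the ladder and use (6), with $p_1|Q|\le\zeta^6$. This gives the first bound.

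Let $Q'$ be the $r$-neighborhood of $Q$. The operator $G_{Q'}+W-e+\zeta^6$ is nonnegative, has norm $\lesssim1$, and has expectation $\zeta^6$ in $\varphi$. Since $F\varphi=G_{Q'}\varphi$, the second bound follows. ∎

Put $R=\lambda^2r$. A state is *stable at $x$* if no quantum operation in $Q(x,R-1)$ lowers its energy, measured with (1), by more than $\zeta$. This holds for all states within $\zeta$ of the ground-state energy, whatever the Hamiltonian is outside $Q(x,R)$.

**Lemma 2.** *Let $Q(x,R)\subset\Lambda$, and let its active sites lie in $Q(x,r)$. Put $W=-\mathcal U^\dagger(\sum q_y)\mathcal U$, summed over these sites, and apply Lemma 1 with $s=2r$. Let $\mathcal U'$ consist of the gates inside $Q(x,R-1)$. Let $Y$ be admissible with $Q(x,2\ell)\subset Y\subset Q(x,R/2)$.*

*(i) Every state that is stable at $x$ satisfies $\langle\mathcal U'(G_Y+W-e)\mathcal U'^\dagger\rangle\lesssim\zeta$.*

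*(ii) For every finite $S\supset Q(x,R)$, $\ \mathrm{gap}(G_Y+W)\ge\mathrm{gap}(H_S)-O^*(\zeta)$.*

*Proof.* By (F1), $\mathcal U'^\dagger H_S\mathcal U'$ and $F+V+W$ have the same commutator with every operator in $Q(x,R-4r)$. They therefore differ only by terms acting outside this square. Let $T$ be $Y$ or a member $T_i$ of a ladder around $Q(x,R/2)$. Then

$$\mathcal U'^\dagger H_S\mathcal U'=G_T+W+I_T+H_T^{\rm out}+O^*(\zeta),\tag{8}$$

where $H^{\rm out}_T$ acts outside $T$. We take expectations in the transformed state.

Replace the state on $T$ by $\varphi$. This leaves $\langle H_T^{\rm out}\rangle$ unchanged and makes $\langle I_T\rangle$ zero. Stability, (5) and the compression of (7) to $T$ give

$$\langle\Gamma_{T\setminus Q}\rangle-\zeta^6\le\langle G_T+W-e\rangle\le\tfrac12\langle\Gamma_{\partial T}\rangle+O^*(\zeta).\tag{9}$$

Thus $d_i=\langle\Gamma_{T_i\setminus Q}\rangle$ obeys $d_i\le d_{i+1}/2+O^*(\zeta)$, and so $d_2\lesssim\zeta$. Both $\partial Y$ and $\partial T_1$ lie in $T_2\setminus Q$. Equation (9) with $T=Y$ proves (i).

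For a ground state of $H_S$, equation (8) with $T=T_1$ now gives

$$E_0(H_S)\ge e+E_0(H^{\rm out}_{T_1})-O^*(\zeta).$$

Use trial vectors $\chi\otimes|0_{T_1\setminus Y}\rangle\otimes\xi$. Here $\xi$ is a ground state of $H_{T_1}^{\rm out}$, and $\chi$ ranges over the span of the two lowest eigenvectors of $G_Y+W$. Since $E_0(G_Y+W)\le e$, the min-max principle proves (ii). ∎

### D. Iteration

*Proof of Proposition 1.* At $k=0$ take $\mathcal U=1$, let $F$ be the pinned atomic Hamiltonian minus its minimum, and let $V$ be the tunneling. Then $\gamma_x=\delta_1$ and $\kappa=0$. Each further step consists of a release, if $k=k_j$, followed by a reduction of the error.

*Release.* For each released center $x\in\Lambda$, apply Lemma 2 with $Q(x,4\ell)\subset Y\subset Q(x,5\ell)$. Adding $W$ removes the pinning. Since $x$ is not resonant, $G_Y+W$ has gap at least $\delta_j/2$.

Conjugate with a unitary $u$ on $Q$ that maps the vacuum to $\varphi$. By (7), the operator

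$$D=u^\dagger\Big(\sum_{X\cap Q\neq\emptyset}f_X+W-e\Big)u$$

satisfies $\|D|0\rangle\|\lesssim\zeta^3$. Keep $P_{Q'}DP_{Q'}$ as one term of the new operator $F'$, and move the remainder into $V$. The local norm of $V$ is then $O^*(\zeta)$.

The new compression $G_Y'$ annihilates the vacuum and equals $u^\dagger(G_Y+W-e)u+O^*(\zeta^3)$. Hence

$$G'_Y\ge\tfrac13\delta_jP_Y\ge\gamma'\sum_{y\in Y}q_y,\qquad\gamma'=\frac{\delta_j}{3|Y|}.$$

The corresponding bound for subsets of $Y$ follows by compression.

Take a ladder around $Q(x,2\ell)$ for every center, and let $T_i$ be the union of their $i$-th members. The operators $G_{T_i^c}$ and $I_{T_i}$ are the same for $F'$ as for $F$, and no term joins two ladders. Average the decomposition of $F'$ and use (6). The resulting weights are

- at least $p_M\gamma'-p_1\ge\zeta^{1/100}$ inside $T_M$;
- at least $\gamma_y/2$ in the rest of each $Y$;
- unchanged elsewhere.

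Sets that are admissible at the next step contain or avoid $Q(x,R_j)$. Their boundaries see neither the changed terms nor the changed weights, so (F4) persists with the same $\kappa$. Lemma 1 therefore applies to $F'$ with the range $r'=5\lambda^2r$. We rename $F'$ as $F$.

*Reduction of the error.* Group the terms of $V$ by a grid of side $100\lambda r'$, so that $V=\sum_aV_a$ with $\|V_a\|\lesssim\zeta$. Apply Lemma 1 to each $V_a$. With $\gamma=\zeta^{1/100}/2$, the eigenvalue equation and (F3) give $|e_a|\lesssim\zeta$ and, for a suitable phase, $\|\varphi_a-|0\rangle\|\lesssim\zeta/\gamma$.

On the corresponding square define $S_a=|\varphi_a\rangle\langle0|-|0\rangle\langle\varphi_a|$, and put $D_a=V_a+[F,S_a]$. Both have norm $O^*(\zeta/\gamma)$, and (7) gives

$$D_a|0\rangle=V_a|0\rangle+F\varphi_a=e_a|0\rangle+O^*(\zeta^2/\gamma).\tag{10}$$

Arrange the gates $e^{S_a}$ in a bounded number of layers with disjoint supports. They transform $F+V$ into $F+\sum_aD_a$, up to terms of local norm $O^*(\zeta^2/\gamma^2)$.

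By (10), $D_a$ equals a constant plus $P(D_a-\langle0|D_a|0\rangle)P$, up to $O^*(\zeta^2/\gamma)$. Here $P=P_X$ for the support $X$ of $D_a$. Add the projected terms to $F$. The remaining error has local norm at most $\zeta^{3/2}=\zeta_{k+1}$.

Any collection of the added terms satisfies $\sum\|f_X\|P_X\le\zeta^{1/2}\Gamma_{\cup X}$. Thus the weights are multiplied by $1-\zeta^{1/2}$, and $\kappa$ becomes $(\kappa+\zeta^{1/2})/(1-\zeta^{1/2})$. This proves (F3). It also proves (F4), because $\sum_k\zeta_k^{1/2}=o(1)$.

All ranges are at most $C\lambda^3r\le r_{k+1}$. The bound on the local norm of $F$ grows by at most a factor $r_{k+1}^C$, which (F2) permits by (3). ∎

We call $x$ *settled at step $k$* if there is a linear functional $c_x$ such that every state stable at $x$ satisfies

$$|\langle OO'\rangle-c_x(O)\langle O'\rangle|\le\zeta_k^{1/3}\|O\|\|O'\|\tag{11}$$

for $O$ in $Q(x,r_k)$ and $O'$ outside $Q(x,\lambda_k^2r_k)$.

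**Lemma 3.** *A site $x$ is settled at step $k$ if $Q(x,\lambda_k^2r_k)$ contains no active site. It is also settled at step $k_j$ if it is isolated and not resonant at test $j$.*

*Proof.* Use a frame in any admissible region containing the square. In both cases $G_Y+W$ has gap at least $\zeta^{1/100}$, by (F3) or by Lemma 2(ii). By Lemma 2(i), the transformed state has weight $1-O^*(\zeta^{0.99})$ on one fixed vector on $Y$. The transformed $O$ acts in $Y$, and $O'$ commutes with $\mathcal U'$. This gives (11). ∎

## IV. Bichromatic potential

### A. Neutral excitations

Varying $\mu$ cannot lift a degeneracy between states of equal particle number. Positivity of the tunneling rates excludes such degeneracies, on a scale that depends on $L_j$ and not on the much larger $R_j$.

**Lemma 4.** *Let the origin be isolated at test $j$, let $S$ be the admissible enlargement of $Q(0,R_j)$ at step $k_j$, and put $b_j=e^{-L_j^4}$. No particle-number sector of $H_S$ contains two eigenvalues at or below $E_0(H_S)+4b_j$.*

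*Proof.* Write $L=L_j$, and let $k$ be the largest step with $r_{k+1}\le L$. By (4), its active set is $A_j$. By (3), $\ln|S|\le C\ln^4\lambda_k$, so $|S|\lesssim1$ and $\|V\|\lesssim\zeta_k$.

Apply Lemma 1 in $S$, with $W$ removing the pinning. Every unit vector with energy at most $E_0+4b_j$ has the form

$$\phi=\mathcal U(\chi\otimes|0\rangle)+O(\zeta_k^{1/3}),\tag{12}$$

with $\chi$ supported in $Q(0,2L)$.

Suppose that two orthonormal such vectors $\phi_1,\phi_2$ lie in one sector. Let $\xi$ denote the occupation configuration outside $Q(0,3L)$. By (12), the two distributions of $\xi$ agree up to $o(1)$ in total variation. Also $\langle\phi_1,\Theta\phi_2\rangle=o(1)$ for every function $\Theta(\xi)$ of modulus one.

The sector has a strictly positive lowest eigenvector $\psi$, of energy $E$, by the Perron-Frobenius theorem. For $\phi=f\psi$,

$$\langle\phi,(H_S-E)\phi\rangle=\tfrac12\sum_{\sigma\ne\sigma'}|H_{\sigma\sigma'}|\,\psi(\sigma)\psi(\sigma')\,|f(\sigma)-f(\sigma')|^2.$$

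The eigenvalue equation bounds the ratio of the values of $\psi$ across one hop by $C|S|/J$.

Any two configurations in the sector with the same $\xi$ are connected by at most $CL^3$ hops inside $Q(0,3L)$. Indeed, one particle can be transferred along a path with one hop per bond, by emptying full sites first. There are at most $e^{CL^2}$ such configurations. The Cauchy-Schwarz inequality along the connecting paths gives

$$\|\phi_i-\Pi\phi_i\|^2\le4b_j\exp\big(CL^3\ln(|S|/J)\big)=o(1),$$

where $\Pi$ projects onto the vectors $f(\xi)\psi$.

For each $\xi$, the vectors $\Pi\phi_1$ and $\Pi\phi_2$ are therefore parallel. Choose $\Theta(\xi)$ to align their phases. Since the two distributions of $\xi$ nearly agree, $\langle\phi_1,\Theta\phi_2\rangle=1-o(1)$, a contradiction. ∎

### B. Addition energies

Cover the parameter space $(\theta,\omega,\mu)$ by cubes of side $e^{-L_j^5}$. In each cube that contains a point at which the origin is isolated at test $j$, fix one such point and its region $S$ from Lemma 4. On the tripled cube, $H_S$ changes by less than $b_j/10$.

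Select the sectors whose lowest level at the chosen point lies within $2b_j$ of the ground state. These levels remain simple within their sectors, with separation at least $b_j$. Let $E_N(\theta,\omega)$ be their energies without the term $-\mu N$. The family $\mathcal G_j$ consists of all functions

$$g=\frac{E_{N'}-E_N}{N'-N}$$

obtained in this way, each with its cube projected to $(\theta,\omega)$.

The number of these functions is at most $B_j=e^{L_j^6}$. By ordinary perturbation theory, so are their $C^3$ norms on the tripled cubes. The Hellmann-Feynman formula also gives $|\nabla_\omega g|\le CR_j^3$. We add the family $\mathcal G_1=\{g_n\}$, for which $B_1=C$ and $\nabla_\omega g=0$. In all cases $B_m=L_{2m}^{o(1)}$.

We call $x$ a *class-$m$ site* if $|g(\theta_x,\omega)-\mu|\le\delta_m$ for some $g\in\mathcal G_m$ whose cube contains $(\theta_x,\omega)$. Every site of $A_2$ has class 1.

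**A site that is isolated and resonant at test $j$ has class $j$.** To see this, translate it to the origin. The two lowest levels of the corresponding $H_S$ are within $\delta_j$ of each other, so they belong to two different selected sectors.

### C. Distribution of the resonances

Put $h_m=\delta_m^{1/2}$ and $\eta_m=L_{2m}^{-1/4}$. With $R_1=1$, define the annulus $\mathcal A_m=\{y:R_m^{20}/2\le|y|\le2Z_m^{20}\}$.

**Lemma 5.** *Outside a set of $(\omega,\mu)$ of measure $CL_{2m}^{-1/10}$, the functions of $\mathcal G_m$ have the following properties on their doubled cubes.*

*(E1) The set of $\theta$ with $|g-\mu|\le\delta_m$ for some $g$ has area at most $h_m$.*

*(E2) $|\nabla_\theta g|\ge\eta_m$ wherever $|g-\mu|\le2\delta_m$.*

*(E3) The points $\theta$, $\theta+\omega y$ and $\theta+\omega z$ cannot each satisfy $|g-\mu|\le2\delta_m$ for some $g$, if $L_{2m}/2\le|y|\le20R_{2m}$ and $L_{2m+1}/2\le|z|\le20Z_m$.*

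*(E4) The set of $\theta$ for which some $g,g'$ and $y\in\mathcal A_m$ satisfy*

$$|\nabla_\theta g(\theta)|\ge\eta_1/2,\qquad|g(\theta)-\mu|\le h_m,\qquad|g'(\theta+\omega y)-\mu|\le h_m$$

*has area at most $h_m^{5/4}$.*

*For (E1) and (E2), the bound on the excluded measure of $\mu$ holds at each fixed $\omega$.*

*Proof.* We drop the index $m$. Property (E1) follows by integrating over $\mu$ and applying Markov's inequality.

Property (E2) is a quantitative Sard estimate [19]. Use squares of side $s=\eta^{1/2}$. If two points of one square have gradient below $\eta$, the trapezoidal rule shows that their values differ by at most $CBs^3$. Summing over squares and functions excludes a measure $CB^2\eta^{1/2}$.

Next consider $f=g(\theta,\omega)-g'(\theta+\omega y,\omega)$. If $\omega$ varies with $\theta+\omega y$ fixed, the gradient of $f$ has modulus at least

$$|y||\nabla_\theta g|-|\nabla_\omega g|-|\nabla_\omega g'|.$$

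This exceeds $1/X$ in two situations: that of (E3), given (E2), with $X=20R_{2m}$, and that of (E4), with $X=2Z^{20}$. On cubes of side $X^{-C}$ the gradient is nearly constant. The relevant part of $\{|f|\le4h\}$ is therefore covered by $X^Ch^{-3}$ four-dimensional cubes of side $h$.

For (E4), the total volume in $(\theta,\omega,\mu)$ is thus at most $Z^Ch^2$. Markov's inequality excludes a measure $Z^Ch^{3/4}$.

For (E3), write $R=R_{2m}$, and let $f_0,f_1,f_2$ be the three functions $g-\mu$, evaluated at the three points. Viewing gradients as complex numbers,

$$\nabla_\omega f_0=O(B),\qquad\nabla_\omega f_1=\bar y\,\nabla_\theta f_1+O(B),\qquad\nabla_\omega f_2=\bar z\,\nabla_\theta f_2+O(B).$$

We divide the $R^Ch^{-3}$ cubes covering the first two conditions into two kinds, using a small number $a$.

Suppose first that, at a relevant point of the cube, the sine of the angle between $\nabla_\theta f_0$ and $\nabla_\theta f_1$ is at most $a$ in modulus. Then a combination $f_1+c_0f_0$ with $|c_0|\le B/\eta$ has $\theta$-gradient at most $aB$ and $\omega$-gradient at least 1. By Taylor's formula, for each $\mu$ the first two conditions confine $\omega$ to a strip of width $R^C(a+h)h$. The possible $\mu$ form an interval of length $CBh$. Summing over cubes, $y$ and the two functions excludes a measure $R^C(a+h)$. We choose $a=R^{-C-1}$.

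In the other cubes, fix $z$, the third function and a point satisfying all three conditions. There is a combination $f_2+c_0f_0+c_1f_1$ with $|c_i|\le B/(\eta a)$ whose $\theta$-gradient vanishes at that point. Its $\omega$-gradient is at least $|z|\eta-R^{C'}$, with an absolute constant $C'$. We fix $K>C'+2$, so that this exceeds 1. The strips now have width $Z^Ch^2$, and the total excluded measure is $Z^Ch$.

By (4), all these contributions obey the stated bound. ∎

Let $\mathcal E$ be the union of the excluded sets, together with the null set $\omega\in\mathbb Q(i)$. Its measure is at most $C/\lambda_0$. The classes $m\ge2$ contribute at most $Ce^{-\lambda_0^{70}/10}$. For $\omega\notin\mathbb Q(i)$ the phases $\theta_x$ are equidistributed for every $\theta$.

**Lemma 6.** *Assume (E3) for all $m$ with $2m+2\le j$. Each site of $A_j$ lies within distance $a_j=10\sum_{2\le i<j}R_i$ of a class-$m$ site with $\lfloor j/2\rfloor\le m<j$. This remains true if $\mu$ is shifted by at most the smallest $\delta_m$ occurring in the assumption.*

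*Proof.* The claim holds for $j=2$. The passage from an even $j$ to $j+1$ is immediate.

Suppose that $x\in A_{2m+2}$ has no site of class $m+1,\dots,2m+1$ within $a_{2m+2}$. Then $x$ was isolated at neither of the tests $2m$ and $2m+1$, since otherwise it would have been released or would have that class. So there are $y\in A_{2m}$ and $z\in A_{2m+1}$ with

$$L_{2m}<|y-x|\le10R_{2m},\qquad L_{2m+1}<|z-x|\le10Z_m.$$

Apply the induction hypothesis to $x,y\in A_{2m}$ and to $z\in A_{2m+1}$. The three sites it provides lie within $a_{2m+2}$ of $x$, so they all have class $m$. Since $a_i\ll L_i$, they violate (E3). The threshold $2\delta_m$ in (E3) allows for the shift of $\mu$. ∎

## V. Phase diagram of the bichromatic potential

### A. Absence of coherence

*Proof of Theorem 1(a,b).* By Lemma 6, the square $Q(x,R_j)$ can meet $A_j$ only if $\theta_x$ lies in a certain closed set. By (E1) and (4), the area of this set is at most

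$$CR_j^2\,h_{\lfloor j/2\rfloor}\le1/R_j.\tag{13}$$

By equidistribution, (13) also bounds the upper density of these sites. All other sites are settled at each step $k_{j-1}<k\le k_j$.

There is always a ground state of definite particle number, so (11) implies $|c_x(a_x^\dagger)|\le C\zeta_k^{1/3}$. Bounding the largest eigenvalue by the Hilbert-Schmidt norm gives

$$\rho_0^2\le\limsup_\Lambda\frac1{|\Lambda|^2}\sum_{x,y}|\langle a_x^\dagger a_y\rangle|^2\le CR_j^2h_{\lfloor j/2\rfloor}+C\zeta_{k_j}^{2/3}.\tag{14}$$

Letting $j\to\infty$ proves (a).

By (13) and the Borel-Cantelli lemma, for almost every $\theta$ the origin is settled at all large steps. Equation (11) with $O'=1$ then gives the unique thermodynamic limit.

For (2), use the largest $k$ with $\lambda_k^2r_k<d/2$. Then $d\le r_{k+2}$, and (3) gives $\lambda_k\ge\frac49\exp\sqrt{(\ln d)/10}$. Inserting this in (11) proves (b). ∎

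### B. Absence of a charge gap

Fix $(\omega,\mu)\notin\mathcal E$, with $\mu$ in the range of $g_n$. We follow the transition $n\to n+1$ at the origin through all scales.

Put $s_m=h_m/Z_m^2$. We construct phases $\vartheta_m$, functions $g^{(m)}\in\mathcal G_m$ and nested sets

$$\mathcal N_m=\{(\theta,\mu'):|\theta-\vartheta_m|\le2s_m,\ |\mu'-\mu|\le2s_m\}$$

with three properties.

- **(P1)** On $\mathcal N_m$, the annulus $\mathcal A_m$ contains no class-$m$ site.
- **(P2)** $|g^{(m)}(\vartheta_m)-\mu|\le h_m/Z_m^4$, and $|\nabla_\theta g^{(m)}|\ge\eta_1/2$ on $\mathcal N_m$.
- **(P3)** On $\mathcal N_m$, one has $\langle n_0\rangle=n+o(1)$ if $g^{(m)}\ge\mu'+\delta_m$, and $\langle n_0\rangle=n+1+o(1)$ if $g^{(m)}\le\mu'-\delta_m$. This holds in all ground states of large regions and, for $m\ge2$, in all states stable at the origin at step $k_m$.

Assume these properties for $m<j$. On $\mathcal N_{j-1}$ we then have

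$$A_i\cap Q(0,R_i^{20})\subset\{0\},\qquad2\le i\le j.\tag{15}$$

For $i=2$ this is (P1). For larger $i$, another active site would lie beyond $R_{i-1}^{20}$ by induction. Lemma 6 would then produce a class-$m$ site in $\mathcal A_m$ for some $m<i$, contradicting (P1).

**Lemma 7.** *Let the parameters lie in $\mathcal N_{j-1}$ and in a tripled cube of test $j$ with region $S$. At most two sectors of $H_S$ have levels within $3b_j$ of the ground state. In each such eigenstate, $n_0$ takes one of the values $n,n+1$ with probability $1-O(J^c)$. If there are two such sectors, they are consecutive, the larger has $n_0\approx n+1$, and*

$$\nabla_\theta(E_{N+1}-E_N)=\nabla g_n+O(J^c).$$

*Proof.* We compare these states at sites $x\ne0$, in three ranges.

For $|x|\le r_1$, resetting $x$ to the vacuum gives $\langle q_x\rangle\le CJ/\delta_1$. The tunneling terms in this range have total norm at most $CJr_1^2$.

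For $r_1<|x|\le4L_j$, choose $k$ with $r_{k+1}<|x|\le r_{k+2}$. By (15) and Lemma 3, $x$ is settled at step $k$. The states are stable there because $3b_j\le\zeta_k$.

For $|x|>4L_j$, use (12) at the chosen point of the cube.

In each range, the expectations of local terms at $x$ agree between the states, and $\mathrm{Cov}(n_0,n_x)$ vanishes, up to small errors. Summed over $x$, these errors are at most

$$Cr_1^2(J/\delta_1)^{1/2}+C\sum_kr_{k+2}^2\zeta_k^{1/3}+C|S|\zeta^{1/3}\le J^c,$$

where $\zeta$ is the accuracy in (12).

Since the total particle number is sharp,

$$\mathrm{Var}(n_0)=-\sum_{x\neq0}\mathrm{Cov}(n_0,n_x)=O(J^c).$$

Thus $n_0$ is concentrated on one integer. This integer is $n$ or $n+1$, because other occupations cost an atomic energy of order one, which resetting the origin would recover.

For two such states, the difference of these integers equals the difference of the total particle numbers. This proves the statements on sectors. The gradient formula follows from the Hellmann-Feynman formula and the same error sum. ∎

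*Construction of $\mathcal N_j$.* For $j=1$, take $g^{(1)}=g_n$ and a point $\theta^\circ$ with $g_n(\theta^\circ)=\mu$. By (E2), its gradient is at least $\eta_1$.

For $j\ge2$, take the segment of half-length $s_{j-1}$ through $\vartheta_{j-1}$ along the gradient of $g^{(j-1)}$. By (P2) and (P3), the ground states of a fixed large region have $\langle n_0\rangle\approx n$ at one end and $\langle n_0\rangle\approx n+1$ at the other.

Consider the phases that admit a ground state with $\langle n_0\rangle\le n+\frac12$, and those that admit one with $\langle n_0\rangle\ge n+\frac12$. These two closed sets cover the segment, so they meet at a point $\theta^\circ$. There, a possibly mixed ground state has $\langle n_0\rangle=n+\frac12$.

By (15), the origin is isolated at $\theta^\circ$, so its cube has a region $S$. If $H_S$ had a gap of at least $\delta_j$, the origin would be settled. Lemma 7 would then force $\langle n_0\rangle$ to be nearly an integer in the large region as well. Hence the gap is below $\delta_j$.

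By Lemmas 4 and 7, the function $g^{(j)}=E_{N+1}-E_N$ belongs to $\mathcal G_j$ and satisfies $|g^{(j)}(\theta^\circ)-\mu|\le\delta_j$. Its gradient is at least $\eta_1/2$ near $\theta^\circ$.

For every $j\ge1$, the set where $|\theta-\theta^\circ|\le1/Z_j$ and $|g^{(j)}-\mu|\le h_j/Z_j^4$ therefore has area at least $h_j/Z_j^7>h_j^{5/4}$. Choose $\vartheta_j$ in this set but outside the set in (E4). This gives (P2). It also gives (P1), since each $g'-\mu'$ changes on $\mathcal N_j$ by only $CB_js_j\ll h_j$. The sets are nested because $1/Z_j\ll s_{j-1}$.

For $j=1$, (P3) follows by resetting the origin. For $j\ge2$, Lemmas 4 and 7 show that the gap of $H_S$ on $\mathcal N_j$ is $|g^{(j)}-\mu'|$. Where this is at least $\delta_j$, the origin is settled. Comparison with the ground state of $H_S$ then gives (P3).

*Proof of Theorem 1(c).* The energy per site has a limit, as one sees by cutting into squares and using equidistribution. Suppose that this limit is affine near $\mu$. Choose $j\ge2$ so large that $\mu_\pm=\mu\pm s_j$ lie inside the affine interval. A ground state at $\mu_+$ then has excess energy $o(|\Lambda|)$ for the Hamiltonian at $\mu_-$.

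Consider the bulk sites $x$ whose phase lies in a sufficiently small open neighborhood of $\vartheta_j$. They have positive density. By (P2) and (P3), the ground state at $\mu_+$ has $\langle n_x\rangle\approx n+1$ at these sites, whereas every state stable at $x$ for $\mu_-$ has $\langle n_x\rangle\approx n$.

At each such site, a local operation therefore lowers the energy at $\mu_-$ by more than $\zeta_{k_j}$. On a well-separated subset of positive density these gains add. The total gain is proportional to $|\Lambda|$, a contradiction. ∎

### C. Aligned lattices

For cosine modulations, the first class of resonances can be controlled without varying $\omega$.

**Lemma 8.** *There is a constant $C$ with the following property for small $s$. If $u_0,u_1,u_2\in\mathbb T$ have mutual distances at least $s$, then the set of $E$ for which some $\theta$ satisfies $|v(\theta+u_i)-E|\le s^C$ for all $i$ has measure at most $s$.*

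*Proof.* We first show that the exact equations allow only finitely many $E$. Write $v(\theta+u)=p\cdot w(u)+p'\cdot w'(u)$, with unit vectors in $\mathbb R^2$, where $p,p'$ encode $\theta$.

The three points $(w(u_i),w'(u_i))$ lie on a sphere and are not collinear. Equality of the three values therefore confines $(p,p')$ to a two-dimensional subspace. If the forms $|p|^2$ and $|p'|^2$ differ on it, there are at most four solutions.

Otherwise the subspace is $p'=\mathsf Op$, with $\mathsf O$ orthogonal. Then $w(u_i)+\mathsf O^Tw'(u_i)$ is a vector $c$ independent of $i$. The unit circles around $0$ and $c$ share the three distinct points $w(u_i)$. Hence $c=0$ and $E=0$.

By compactness, for each $s$ some positive tolerance makes the measure at most $s$, uniformly in the $u_i$. In terms of sines, cosines and chordal distances, the sets of allowed $E$ form a semialgebraic family. Each consists of a uniformly bounded number of intervals, so its measure is a semialgebraic function of the parameters [20].

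The supremum of the permitted tolerances up to 1 is thus a positive semialgebraic function of $s$. Such a function is bounded below by a power of $s$ near zero [20]. ∎

The value $E=0$ in this proof is the band center, where the weakly modulated lines of [8,9] occur.

*Proof of Theorem 2.* We verify the class-1 conditions simultaneously for $|\omega-\beta|\le J$. Properties (E1) and (E2) do not involve $\omega$. Since the bands are disjoint, only one $g_n$ is relevant at a given $\mu$. Replacing $\omega$ by $\beta$ changes the relevant values by at most $JZ_1^C\ll\delta_1$.

For (E3), apply Lemma 8 with $s=Z_1^{-\tau-5}$ to the $O(Z_1^4)$ pairs $y,z$. This excludes a measure $C/Z_1$ of $\mu$.

For (E4), the difference $v(\theta)-v(\theta+\beta y)$ is a sum of one sine in each coordinate. One of the two amplitudes is at least $Z_1^{-C}$. The difference is therefore $O(h_1)$ only on an area $Z_1^Ch_1^{1/2}$. The volume in $(\theta,\mu)$ is at most $Z_1^Ch_1^{3/2}$, and Markov's inequality excludes a measure $Z_1^Ch_1^{1/4}$.

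The higher classes exclude a total measure of at most $Ce^{-\lambda_0^{70}/10}$. This is negligible compared with the volume of the set in (b), which proves (b).

For (a), impose also (E1) for $m=2,3$ at the fixed frequency $\omega=\beta$. Lemma 6 for $j=4$ requires (E3) only for class 1. Equation (14) with $j=4$ then gives $\rho_0\le C\delta_2^{1/6}$, and $\delta_2=e^{-\lambda_0^{300}}$. ∎

## VI. Conclusion

We have proved that the 2d BH model in a bichromatic potential has a BG phase, in the sense of a ground state with rapidly decaying correlations, no condensate and no charge gap. Three consequences concern the picture obtained in [4].

First, the phase exists in the full quantum model with all three BH parameters modulated. No mean-field percolation criterion is needed to define it.

Second, as $J\to0$ the BG fills the atomic bands up to a set of parameters of vanishing measure. These bands depend only on $\epsilon$ and $U$. A modulation of the positive tunneling rates, however large in relative terms, does not change this limiting phase diagram. It may still matter at the larger tunneling rates considered in [4].

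Third, in the aligned geometry any channels with a condensate density above $\exp(-|\ln J|^{100})$ have a total width in $\mu$ that tends to zero. For most parameters, a detuning and misalignment smaller than every power of $J$ already gives an exact BG.

The results have several limitations. The threshold for $J$ is not quantitative and depends on the occupation cutoff. We show that the density has no plateau at the given $\mu$, but we do not bound its derivative from below, and we do not analyze the superfluid stiffness. The exact vanishing of $\rho_0$ for perfectly aligned lattices remains open, as does the case of uncorrelated disorder.
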